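\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cY}{\mathcal Y}
\newcommand{\y}{\mathbf y}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\grass}{\mathrm{Grass}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Lev}{Lev}
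\DeclareMathOperator{\Ind}{Ind}

\begin{document}

\title{\bf Sharp asymptotics for the local topology\\ of random complex submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a compact complex manifold of dimension $n$, $L$ a positive line bundle and $E$ a Hermitian holomorphic vector bundle of rank $r<n$ over $M$, and $U\subset M$ an open set with smooth boundary. Let $Z$ be the zero locus, of dimension $m=n-r$, of a Gaussian holomorphic section of $E\otimes L^d$. Gayet proved that $\E b_i(Z\cap U)=o(d^n)$ for $i\ne m$. We find the true behaviour of these averages. If the Levi form of $\partial U$ has at least $k$ positive eigenvalues somewhere, then $\E b_{m-k}(Z\cap U)-b_{m-k}(U)$ is asymptotic to a positive boundary integral times $d^{\,n-1-\binom{k+2}2}$, with an extra factor $\log d$ for $k=1$. Otherwise it is exponentially small. We obtain the corresponding result above the middle degree, and five terms of the expansion of $\E b_m(Z\cap U)$. As a consequence, we find exactly the degrees in which the Lefschetz hyperplane theorem holds inside $U$ with probability tending to one.
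\end{abstract}

\textsc{Mathematics subject classification 2020}: 32L05; 60G15; 32Q55.

\tableofcontents

\section{Introduction}

This article compares the homology of a fixed domain with the homology of its intersection with a random complex submanifold of large degree.

\paragraph{Projective manifolds.}
Let $M$ be a compact connected complex manifold of dimension $n\ge2$, and $(L,h_L)$ a holomorphic line bundle whose first Chern form $\omega$ is positive. We use the K\"ahler metric defined by $\omega$, with volume form $\omega^n/n!$. Let $(E,h_E)$ be a Hermitian holomorphic vector bundle of rank $r\in\{1,\dots,n-1\}$, and put $m=n-r$. Given an $L^2$-orthonormal basis $(s_i)$ of $H^0(M,E\otimes L^d)$, consider the random section
\[
s=d^{-n/2}\sum_i \zeta_is_i ,
\]
where the $\zeta_i$ are independent standard complex Gaussians, $\E|\zeta_i|^2=1$. Its zero locus $Z_s$, which the normalization does not affect, is almost surely smooth of dimension $m$ for large $d$. Let $U\subset M$ be the interior of a compact codimension $0$ submanifold with smooth, possibly empty, boundary, and let $U'=M\setminus\overline U$. Homology is taken with coefficients in any fixed field. Our starting point is the following theorem.

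\begin{theorem}[Gayet {\cite[Theorem 1.3]{gayet}}]\label{old}
As $d\to\infty$, one has $\E b_i(Z_s\cap U)=o(d^n)$ for $i\neq m$, and
$\E b_m(Z_s\cap U)=\binom{n-1}{r-1}d^n\int_U\omega^n+o(d^n)$.
\end{theorem}

For $U=M$ much more is true, since the Lefschetz theorem gives $b_i(Z_s)=b_i(M)$ for $i<m$. For a general $U$, the boundary meets about $d^{n-1/2}$ disjoint balls of the natural radius $d^{-1/2}$, so one could expect corrections of this order. They are in fact far smaller, and they are governed by the Levi form.

For a smooth real function $\varphi$, write $\Lev\varphi(v)=\sum\partial_a\bar\partial_b\varphi\,v_a\bar v_b$. For $x\in\partial U$, let $\cL_x$ be the Levi form of the signed distance to $\partial U$ (negative in $U$), restricted to the complex tangent space $T^\C_x\partial U$. Let $p(U)$ be the maximum over $x$ of the number of positive eigenvalues of $\cL_x$, with $p(U)=0$ if $\partial U=\emptyset$. For $1\le k\le m$ put
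\[
\nu_k=n-1-\binom{k+2}2,\qquad
\lambda_k(d)=\begin{cases}d^{\nu_1}\log d=d^{n-4}\log d&\text{if }k=1,\\ d^{\nu_k}&\text{if }k\ge2,\end{cases}
\]
and
\begin{equation}\label{Ck}
C_k(U)=\int_{\partial U}\int_{N\in\grass_\C(k,T_x^\C\partial U)}\Psi_k(\cL_{x|N})\,dN\,d\vol(x).
\end{equation}
Here $dN$ is the invariant probability measure, and $\Psi_k$ is the continuous function of a Hermitian form defined by~\eqref{Psi}. It depends only on $n,r,k$, is positive on positive definite forms and vanishes on all other forms. Hence $C_k(U)>0$ exactly when $k\le p(U)$. Here is the main result.

\begin{theorem}\label{main}
In the setting above, there is $c>0$ such that for every $1\le k\le m$, as $d\to\infty$,
\begin{align*}
\E b_{m-k}(Z_s\cap U)-b_{m-k}(U)&=\begin{cases}(C_k(U)+o(1))\,\lambda_k(d)&\text{if }k\le p(U),\\ O(e^{-cd})&\text{otherwise,}\end{cases}\\
\E b_{m+k}(Z_s\cap U)-b_{m+k+2r}(U)&=\begin{cases}(C_{k+1}(U')+o(1))\,\lambda_{k+1}(d)&\text{if }k<\min(m,p(U')),\\ O(e^{-cd})&\text{otherwise.}\end{cases}
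\end{align*}
Moreover, there are real numbers $a_1,a_2,a_3$ such that
\[
\E b_m(Z_s\cap U)=\binom{n-1}{r-1}d^n\int_U\omega^n+\sum_{l=1}^3a_ld^{n-l}+(C_1(U)+o(1))\,d^{n-4}\log d.
\]
\end{theorem}

Together with a second moment estimate, the proof gives the exact range of a local Lefschetz theorem.

\begin{corollary}\label{lefschetz}
With probability $1-O(e^{-cd})$, the map $H_i(Z_s\cap U)\to H_i(U)$ is onto for all $i\le m$. For $1\le k\le m$, the probability that it is an isomorphism in degree $m-k$ tends to $1$ if and only if $\binom{k+2}2\ge n$ or $k>p(U)$.
\end{corollary}

\begin{example}
Let $U$ be a round ball in an affine chart of $\C P^n$, and let $Z_s$ be the curve cut out by $n-1$ independent Fubini--Study random polynomials of degree $d$. The mean number of components of $Z_s\cap U$ is $1+(C+o(1))d^{n-4}\log d$, with $C>0$. Thus $Z_s\cap U$ is connected with high probability for $n\le3$, whereas for $n=4$ it has a logarithmic number of components on average. For every $n$, the part of $Z_s$ outside the ball is connected except with exponentially small probability.
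\end{example}

\begin{remark}
\begin{enumerate}
\item If $r=1$ and $U$ is connected, then $Z_s\cap U$ is connected with probability tending to $1$, in every dimension and whatever the Levi form.
\item For $k=1$, the function $\Psi_1$ is a positive multiple of $\cL\mapsto\max(\cL,0)^7$.
\item There is no term of order $d^{n-1/2}$ in $\E b_m$. The coefficient $a_1$ need not vanish: it equals $-(n+1)$ for hypersurfaces of degree $d$ in $U=\C P^n$. We do not compute the $a_l$ in closed form.
\end{enumerate}
\end{remark}

\paragraph{Related results.}
The equidistribution of $Z_s$ goes back to Shiffman and Zelditch~\cite{SZ}. Recent refinements concern mean currents~\cite{BCLM}, fluctuations~\cite{guo} and curvature~\cite{AG}. For the Betti numbers of $Z_s\cap U$, we know of no earlier improvement of Theorem~\ref{old}.

Gayet and Welschinger~\cite{GW} estimated mean Betti numbers by counting the critical points of a fixed function restricted to $Z_s$. Gayet~\cite{gayet} observed that in the complex case most of these points have index $m$, because the Hessian is close to the real part of a complex quadratic form. We build on this observation. Complex symmetric random matrices were used to sort critical points by index in~\cite{DSZ}. Our Lemma~\ref{shift} is a weighted form of Bott's proof of the Lefschetz theorem~\cite{bott}, extended to vector bundles by Griffiths~\cite{griffiths}, combined with quantitative transversality in the style of Donaldson~\cite{donaldson}. Comparing filtrations up to a shift, and following the lifetime of a critical point, are ideas from persistent homology~\cite{CEH}; see~\cite{BPPPSS} for their use with nodal sets.

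\paragraph{Ideas of the proof of Theorem~\ref{main}.}
Write $U=\{\rho<0\}$ and $\eps=(\pi d)^{-1/2}$. Bott's argument shows that a relative class of the pair $(\{\rho<t\},Z_s\cap\{\rho<t\})$, of degree at most $m$, dies when $t$ increases by $O(\eps^2\log d)$. So the failure of the Lefschetz theorem in degree $m-k$ comes from critical points of $\rho_{|Z_s}$ of index $m-k$ very close to $\partial U$. At such a point, a complex quadratic form has $k$ singular values of size $\eps$. This gives a density $\eps^{k(k+3)-2n}$ of such points.

In the $k$ soft directions, the rescaled function looks like $\eps A+\re g_3$, with $A$ a positive quadratic form and $g_3$ a cubic form. In the original units, the well has a depth of order $\eps^4|g_3|^{-2}$, and the point matters only if it lies within this distance of $\partial U$. This explains the order $\eps^{k(k+3)+4-2n}=(\pi d)^{\nu_k}$. For $k=1$ the mean of $|g_3|^{-2}$ diverges logarithmically, and the quartic term cuts it off at $|g_3|\approx\eps^{1/2}$. The other degrees follow from duality and from the Euler characteristic.

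\paragraph{Structure of the article.}
Section~\ref{prel} contains the topology and the local analysis, both deterministic. Section~\ref{kr} gives the Kac--Rice formula and the estimates drawn from it. Section~\ref{app} combines them and proves Theorem~\ref{main} and Corollary~\ref{lefschetz}.

\section{Deterministic geometric preliminaries}\label{prel}

Throughout, $d$ is large, $Z=Z_s$, and $C,c$ are positive constants which may change from line to line but do not depend on $d$, $s$ or the point of $M$. Fix a Morse function $\rho$ on $M$, negative on $U$, positive on $U'$, and equal to the signed distance to $\partial U$ on a collar $\{|\rho|\le t_0\}$. Fix $C_0\ge1$ bounding the norms of $d\rho$ and $\Lev\rho$. For a function $\varphi$, put
\[
\cH_i^\varphi(t)=H_i\big(\{\varphi<t\},Z\cap\{\varphi<t\}\big),\qquad \cH_i=\cH_i^\rho,\qquad Z^t=Z\cap\{\rho<t\}.
\]
For $1\le k\le m+1$, the \emph{$k$-th defect} is $e_k(U)=\dim H_{m-k+1}(U,Z\cap U)$.

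\begin{definition}
The section $s$ is \emph{generic} if it vanishes transversally, $Z$ avoids the critical points of $\rho$, and $\rho_{|Z}$ is Morse with $0$ as a regular value. For $0<\eta\le d^{-2}$, it is \emph{$\eta$-regular} if $\sup|s|\le1/\eta$ and the smallest of the $r$ singular values of $\nabla s$ is at least $\eta$ wherever $|s|\le\eta$. Here $\nabla$ is the Chern connection.
\end{definition}

\subsection{A shifted Lefschetz theorem}

\begin{lemma}\label{shift}
Let $s$ be $\eta$-regular, $\theta\ge\eta$, $\delta=24\,\theta d^{-1}\log(1/\eta)$ and $a<b$. Let $\varphi:M\to\R$ be smooth with $|d\varphi|\le3C_0$. Assume that on $\{a-\delta\le\varphi\le b+\delta\}$ the form $\Lev\varphi$ has at most $q$ eigenvalues larger than $\theta$. Then for $i\le m-q$, the groups $\cH_i^\varphi(a)$ and $\cH_i^\varphi(b)$ have the same image in $\cH_i^\varphi(b+\delta)$.
\end{lemma}

\begin{proof}
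Put $\delta_1=\delta/4$, $\Omega=\{|s|<\eta^3\}$ and
\[
\psi=\varphi+\frac\theta d\log|s|^2,\qquad P_t=\{\psi<t\}\supset Z.
\]
We have $|\psi-\varphi|\le\delta_1$ outside $\Omega$, and $\psi\le\varphi$ in $\Omega$. Hence $\{\varphi<t-\delta_1\}\subset P_t\subset\{\varphi<t+\delta_1\}\cup\Omega$.

Where $0<|s|\le\eta$, the gradient of $|s|$ has norm at least $\eta$. Move each point along $-\nabla|s|/|\nabla|s||^2$ for the time $\min(|s|,(2\eta^3-|s|)_+)$. The speed is at most $1/\eta$. So we get a continuous homotopy of $M$ which fixes $Z$, moves points by at most $\eta^2$, and ends with a map $\pi$ sending $\Omega$ into $Z$. It changes $\varphi$ by at most $3C_0\eta^2\le\delta_1$. By excision we obtain maps, compatible with increasing $t$,
\begin{multline*}
H_i(P_t,Z)\to H_i(\{\varphi<t+\delta_1\}\cup\Omega,\Omega)\\
\cong H_i(\{\varphi<t+\delta_1\},\{\varphi<t+\delta_1\}\cap\Omega)\xrightarrow{\pi_*}\cH_i^\varphi(t+2\delta_1).
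\end{multline*}
Because of the homotopy, their composition with $\cH_i^\varphi(t-\delta_1)\to H_i(P_t,Z)$ is the map induced by inclusion. Choose regular values $a'\in[a-3\delta_1,a-2\delta_1]$ and $b'\in[b+\delta_1,b+2\delta_1]$ of $\psi$. It now suffices to show that $H_i(P_{b'},P_{a'})=0$ for $i\le m-q$.

In $\Omega\setminus Z$ the gradient of $\frac\theta d\log|s|^2$ has norm at least $2\theta/(d\eta^2)\ge2d>3C_0$. So a critical point of $\psi$ with value in $[a',b']$ lies outside $\Omega$, and therefore in $\{a-\delta\le\varphi\le b+\delta\}$. If $\mathcal R$ denotes the curvature of $E\otimes L^d$, then
\[
\Lev(\log|s|^2)(v)=\frac{|\nabla_vs|^2}{|s|^2}-\frac{|\langle\nabla_vs,s\rangle|^2}{|s|^4}-\frac{\langle\mathcal R(v,\bar v)s,s\rangle}{|s|^2}.
\]
On the space $\{v:\nabla_vs\in\C s\}$, of dimension at least $m+1$, this is at most $-(\pi d-C)|v|^2\le-2d|v|^2$. Hence $\Lev\psi$ is negative definite on a complex subspace of dimension at least $m+1-q$. Inside it, a real subspace on which the Hessian of $\psi$ is nonnegative contains no complex line, so has at most half the real dimension. Thus the Hessian has at least $m+1-q$ negative eigenvalues. This persists for the critical points of a $C^2$-small Morse perturbation of $\psi$ on the compact set $\{a'\le\psi\le b'\}$, and Morse theory concludes.
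\end{proof}

From now on, $\delta=24\,C_0d^{-1}\log(1/\eta)$, and we assume $2\delta\le t_0$. Taking $\varphi=\rho$, $\theta=C_0$, $q=0$ and $a<\min\rho$, we get for every $\eta$-regular section
\begin{equation}\label{zero}
\cH_i(t)\to\cH_i(t+\delta)\ \text{ is zero, for all }t\in\R\text{ and }i\le m.
\end{equation}

\begin{proposition}\label{identities}
Let $s$ be generic and $\eta$-regular. Then $H_i(Z\cap U)\to H_i(U)$ is onto for $i\le m$, so that $e_{m+1}(U)=0$. For $1\le k\le m$,
\[
b_{m-k}(Z\cap U)=b_{m-k}(U)+e_k(U),\qquad b_{m+k}(Z\cap U)=b_{m+k+2r}(U)+e_{k+1}(U').
\]
\end{proposition}

\begin{proof}
The inclusion $\{\rho<-\delta\}\subset U$ is a homotopy equivalence. So $H_i(U)\to\cH_i(0)$ factors through $\cH_i(-\delta)$, and it vanishes for $i\le m$ by~\eqref{zero}. The exact sequence of the pair gives the surjectivity and the first identity. The same holds for $U'$, using $-\rho$. Also, \eqref{zero} with $t>\max\rho$ gives $H_i(Z)\cong H_i(M)$ for $i<m$.

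Let $i=m-k$. By Lefschetz duality, $b_{m+k}(Z\cap U)=b_i(Z,Z\cap U')$ and $b_{m+k+2r}(U)=b_i(M,U')$. Now
\begin{multline*}
b_i(Z,Z\cap U')=\dim\operatorname{coker}\big(H_i(Z\cap U')\to H_i(M)\big)\\
+\dim\ker\big(H_{i-1}(Z\cap U')\to H_{i-1}(M)\big),
\end{multline*}
and $b_i(M,U')$ is given by the same formula with $U'$ in place of $Z\cap U'$. By surjectivity, the two cokernels agree and the dimensions of the two kernels differ by $e_{k+1}(U')$.
\end{proof}

\begin{proposition}\label{flat}
Let $p(U)<k\le m$, and $\eta=e^{-cd}$ with $c>0$ small enough. If $s$ is generic and $\eta$-regular, and $\rho_{|Z}$ has no critical value in $[-\eta,0]$, then $e_k(U)=0$.
\end{proposition}

\begin{proof}
Let $\chi(y)=2y+1-\sqrt{1+y^2}$, so that $\chi(0)=0$, $1<\chi'<3$ and $\chi''<0$. For small $t>0$ put $\varphi=t\chi(\rho/t)$. Then $\Lev\varphi=\chi'\Lev\rho+t^{-1}\chi''|\partial\rho|^2$. At a point of $\{-3t\le\rho\le0\}$, since eigenvalues are Lipschitz, there is a subspace $W\subset\ker\partial\rho$ of codimension at most $k-1$ on which $\Lev\rho\le Ct|\cdot|^2$. For $v\in W$ and $v'\perp\ker\partial\rho$,
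\[
\Lev\varphi(v+v')\le Ct|v|^2+C|v||v'|+(C-c_0/t)|v'|^2\le C_1t|v+v'|^2
\]
as soon as $t\le t_1$, for suitable constants $c_0,t_1>0$ and $C_1\ge1$.

Choose $c$ with $24C_1c\le1$ and $24C_0c\le t_1$. For $\eta\le t\le t_1$, apply Lemma~\ref{shift} with $\theta=C_1t$, $q=k-1$, $a=t\chi(-2)$ and $b=t\chi(-1)$. The shift is at most $t$, so the hypothesis is only needed on $\{-3t\le\rho\le0\}$. For $i=m-k+1$, we find that $\cH_i(-t)$ and $\cH_i(-2t)$ have the same image in $\cH_i(0)$. This image is all of $\cH_i(0)$ for $t=\eta$. By~\eqref{zero}, the image of $\cH_i(-t)$ is zero for $t\ge t_1$. Doubling $t$ repeatedly gives $\cH_i(0)=0$.
\end{proof}

\subsection{Defects and critical points}

Fix $1\le k\le m$ and put $j=m-k$. From now on, critical points are those of $\rho_{|Z}$, with $s$ generic. Let $t$ be a critical value and $t^+$ a slightly larger number. The group $H_j(Z^{t^+},Z^t)$ has a basis $[x]$ indexed by the critical points of index $j$ and value $t$. Up to sign, $[x]$ is represented by any \emph{descending disc}: a $j$-disc in $Z$ centred at $x$, on whose tangent space the Hessian is negative definite, and on which $\rho<t$ away from $x$.

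\begin{definition}
A critical point $x$ of index $j$ and value $t<0$ \emph{survives} if $[x]\ne0$ in $H_j(Z^0,Z^t)$. It is \emph{protected} if it is the centre of a compact embedded $(2m-j)$-disc $\Gamma\subset Z$, possibly with corners, such that the Hessian is positive definite on $T_x\Gamma$, $\rho>t$ on $\Gamma\setminus\{x\}$, and $\rho\ge0$ on $\partial\Gamma$.
\end{definition}

Let $\cN^{\rm surv}$ and $\cN^{\rm prot}$ count the surviving and the protected points of index $j$ with value in $[-\delta,0)$. Let $\cN^{\rm low}$ count all critical points of index $j-1$ with value in $[-2\delta,0)$.

\begin{lemma}\label{count}
If $s$ is generic and $\eta$-regular, then $\cN^{\rm prot}-\cN^{\rm low}\le e_k(U)\le\cN^{\rm surv}$.
\end{lemma}

\begin{proof}
For $-t_0\le t\le0$ we have $\cH_i(t)\cong H_i(U,Z^t)$. By~\eqref{zero} and the exact sequences of the triples $(U,Z^0,Z^{-\delta})$ and $(U,Z^{-\delta},Z^{-2\delta})$,
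\begin{equation}\label{triple}
b_j(Z^0,Z^{-\delta})=e_k(U)+\dim\cH_j(-\delta),\qquad\dim\cH_j(-\delta)\le b_{j-1}(Z^{-\delta},Z^{-2\delta}).
\end{equation}
Filter $H_j(Z^0,Z^{-\delta})$ by the images of the groups $H_j(Z^t,Z^{-\delta})$. The filtration jumps only at critical values $t\in[-\delta,0)$. The graded piece at $t$ is isomorphic to the image in $H_j(Z^0,Z^t)$ of the kernel of
$\partial_t:H_j(Z^{t^+},Z^t)\to H_{j-1}(Z^t,Z^{-\delta})$.
Its dimension is at most the number of surviving points of value $t$, which gives the upper bound.

If $x$ is protected, then $\Gamma\cap Z^0$ is a closed cooriented submanifold of $Z^0$, without boundary and disjoint from $Z^t$. Its Thom class defines an element of $H^j(Z^0,Z^t)$ which is $\pm1$ on $[x]$ and $0$ on the other basis elements. So the graded piece has dimension at least the number of protected points of value $t$, minus $\operatorname{rank}\partial_t$. Across $t$, the number $b_{j-1}(Z^t,Z^{-\delta})$ loses $\operatorname{rank}\partial_t$ and gains at most one for each critical point of index $j-1$. Hence $\sum_t\operatorname{rank}\partial_t$ is at most the number of such points with value in $[-\delta,0)$. The Morse inequality for the last term of~\eqref{triple} completes the proof.
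\end{proof}

\subsection{The lifetime of a critical point}\label{local}

At each $x\in M$ with $d\rho(x)\ne0$, choose holomorphic coordinates $z$, centred and orthonormal at $x$, and holomorphic frames of $E$ and $L$, such that
\[
\rho=\rho(x)+|d\rho(x)|\big(\re z_n+\Lambda_x(z)\big)+O(|z|^3),
\]
$h_E=\mathrm{Id}+O(|z|^2)$ and $h_L=e^{-\pi|z|^2+O(|z|^3)}$. Here $\Lambda_x$ is a real quadratic form, of norm at most $C/|d\rho(x)|$. We make these choices measurably in $x$, with uniform bounds. In the collar, we add a holomorphic quadratic form to $z_n$ so that $\Lambda_x=\Lev\rho(x)$, and we take the coordinate bases parallel along the geodesics normal to $\partial U$. If $x_0$ is the projection of $x$ on $\partial U$, then $\Lambda_x=\cL_{x_0}+O(|\rho(x)|)$ on $\C^{n-1}=\{z_n=0\}$.

For a homogeneous polynomial $g$, we write $|g|$ for its maximum modulus on the unit sphere. The determinant of a real quadratic form means that of its Hessian matrix in an orthonormal basis. Put $\eps=(\pi d)^{-1/2}$ and
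\[
S(z)=s(\eps z)=S_0+S_1+S_2+\cdots\in\C^r,\qquad\phi(z)=\frac{\rho(\eps z)-\rho(x)}{\eps|d\rho(x)|},
\]
with $S_i$ homogeneous of degree $i$. Write $\alpha=S_1$ and $K=\ker\alpha$. The point $x$ is critical if and only if $S_0=0$ and $\xi\alpha=z_n$ for a (unique) linear form $\xi$ on $\C^r$. In this case $K\subset\C^{n-1}$, and $\{S=0\}$ is locally the graph of a holomorphic map $w:K\to K^\perp$ with $w=O(|z|^2)$. On this graph the coordinate $z_n$ equals
\begin{equation}\label{f}
f(z)=-\xi(S_2+S_3+\cdots)(z+w(z)).
\end{equation}
So the quadratic part of $\phi$ on $\{S=0\}$ is
\[
h=\re Q+\eps\Lambda_{x|K},\qquad\text{where }Q=-\xi S_{2|K}.
\]

Assume now that $x$ has index $j=m-k$ and that $-\eps\le\rho(x)<0$. In suitable orthonormal coordinates of $K$ we have $Q=\sum\sigma_iu_i^2$, with $0\le\sigma_1\le\dots\le\sigma_m$ (Takagi factorization). The eigenvalues of $\re Q$ are the $\pm\sigma_i$, so Weyl's inequalities give
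\begin{equation}\label{weyl}
\sigma_k\le C_0\eps,\qquad|\det h|\le C\eps^{2k}\prod_{l>k}(1+\sigma_l)^2.
\end{equation}
If $k<m$ we assume $\sigma_k<\sigma_{k+1}$, which will hold almost surely. Let $N$ be the span of the first $k$ axes and $N'$ the span of the others. Write $Q=\eps P\oplus Q''$ on $K=N\oplus N'$, so that $|P|\le C_0$, and put
\[
A=\cL_{x_0|N}+\re P.
\]
For small $u\in N$, let $v_0(u)=O(|u|^2)$ be the critical point of $N'\ni v\mapsto f(u+v)$ near $0$. Expand
\[
g(u)=f(u+v_0(u))=\eps P(u)+g_3(u)+g_4(u)+\cdots.
\]
Comparing degrees in~\eqref{f}, we see that $g_3$ is the cubic part of $f_{|N}$, and that
\begin{equation}\label{triangular}
g_i=-\xi S_{i|N}+(\text{a function of }\xi,\alpha,S_2,\dots,S_{i-1}),\qquad i=3,4.
\end{equation}
Finally, let $\sigma=\min(1,\sigma_{k+1})$, with $\sigma=1$ if $k=m$. Let $\varsigma$ be the minimum of $1$ and of the singular values of $\alpha$. Put
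\[
R=\sigma\varsigma^2,\qquad\ell=\min\Big(\frac\eps{|g_3|},\sqrt{\frac\eps{|g_4|}}\Big),\qquad
D(A,g_3)=\frac4{27}\Big(\max_{A(u)=1}|\re g_3(u)|\Big)^{-2},
\]
the last quantity being defined for $A>0$. We call $x$ \emph{tame} if $\max(\eps,\ell)\le\eps^{1/10}R$.

\begin{lemma}\label{life}
Let $x$ be as above, and assume $\sup_M|s|\le\log d$.
\begin{enumerate}
\item If $x$ is tame and survives, then $|\rho(x)|\le C\eps^2\ell^2$.
\item Fix $\kappa\in(0,1/4)$, and assume $R\ge\kappa$, $A\ge\kappa|\cdot|^2$ and $|g_3|\ge\eps^{1/2-\kappa}$. Then $x$ is protected if $|\rho(x)|\le(1-o(1))\eps^4D(A,g_3)$, and it does not survive if $|\rho(x)|\ge(1+o(1))\eps^4D(A,g_3)$. Here $o(1)$ is a positive sequence depending only on $\kappa$ and $d$.
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases $x$ is tame, so $\sigma\ge R\ge\eps^{9/10}$.

\emph{Normal form.} We have $|S|\le C\log d$ on the unit ball. By the Cauchy estimates and the contraction principle, $w$ is defined and bounded by $R_1=c\varsigma/\log d$ on $\{|z|\le R_1\}$. Hence $|w(z)|\le|z|^2/R_1$, and the third derivatives of $f$ are $O(R_1^{-2})$ on $\{|z|\le R_1/2\}$. By the contraction principle again, $v_0$ is defined and bounded by $R_2=c\sigma R_1^2$ on $\{|u|\le R_2\}$. Hence $|v_0(u)|\le|u|^2/R_2$ and $|g_i|\le R_2^{-i}$. Note that $R_2=cR/\log^2d\ge\eps$.

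Let $u\in N$ and $v\in N'$ have norms at most $\eps^{1/20}R$, which is at most $\eps^{1/30}R_2$. Then $\sum_{i>100}|g_i(u)|=o(\eps)|u|^2$, and
\[
f(u+v_0(u)+v)=g(u)+Q''(v)+O\big(R_1^{-2}(|u|+|v|)|v|^2\big)=g(u)+Q''(v)+o(\sigma)|v|^2.
\]
The point $z'$ of the graph above $u+v_0(u)+v$ equals $u+v+o(|u|+|v|)$. Denote by $\Phi(u,v)$ the value $\phi(z')=\re z'_n+\eps\Lambda_x(z')+O(\eps^2|z'|^3)$. Since $\eps=o(\sigma)$ and $\eps|u||v|\le\sqrt{\eps/\sigma}\,(\eps|u|^2+\sigma|v|^2)$, we get, uniformly,
\begin{equation}\label{normal}
\Phi(u,v)=\eps A(u)+\re G(u)+\re Q''(v)+o(1)\big(\eps|u|^2+\sigma|v|^2\big),
\end{equation}
where $G=g_3+\dots+g_{100}$.

Let $Y_\pm\subset N'$ be real $j$-dimensional subspaces on which $\pm\re Q''\ge\sigma|\cdot|^2$. Given $u_0\in N$ and $\lambda>0$, consider the $(j+1)$-chain
\[
\mathcal C(u_0,\lambda)=\{(tu_0,v):\ 0\le t\le1,\ v\in Y_-,\ |v|\le\lambda\}.
\]
By~\eqref{normal}, its face $t=0$ is a descending disc. So if $\Phi<0$ on the other faces and $x$ survives, then $|\rho(x)|\le\eps\max_{\mathcal C}\Phi$.

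\emph{Proof of 1.} By the maximum principle, compactness and scaling, there is $c_1\in(0,1)$, depending only on $k$, such that $\max_{|u|\le\lambda}(-\re G)\ge c_1\sum_{i=3}^{100}|g_i|\lambda^i$ for all $\lambda>0$. Choose $\lambda$ such that $c_1\sum_{i=3}^{100}|g_i|\lambda^{i-2}=(2C_0+2)\eps$. Then $\lambda\le C\ell$, so~\eqref{normal} applies. There is $u_0$ with $|u_0|\le\lambda$ and $\re G(u_0)\le-(2C_0+2)\eps\lambda^2$. Since $|A|\le2C_0$, we have $\Phi<0$ on the face $t=1$ of $\mathcal C(u_0,\lambda)$. On the whole chain, $\Phi\le C\eps\lambda^2-\sigma|v|^2/2$, which is negative for $|v|=\lambda$. The first assertion follows.

\emph{Proof of 2.} Put $\mu=\max_{A=1}|\re g_3|\ge c|g_3|$. For $|u|=O_\kappa(\eps/\mu)=O_\kappa(\eps^{1/2+\kappa})$, the terms of $G$ of degree at least $4$ are $O_\kappa(|u|^4\log^8d)=o(\eps)|u|^2$. So we may replace $G$ by $g_3$ in~\eqref{normal}. The maximum of $\eps t^2-\mu t^3$ over $t\ge0$ is $\eps^3D(A,g_3)$, attained at $t=2\eps/(3\mu)$. Choose $u_1$ with $A(u_1)=1$ and $\re g_3(u_1)=-\mu$. On $\mathcal C(2\eps u_1/\mu,\eps/\mu)$ we have $\Phi\le(1+o(1))\eps^3D(A,g_3)$, and $\Phi<0$ on the faces other than $t=0$. This proves the claim about survival.

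Now let $\Gamma=\{(u,v):A(u)\le(2\eps/3\mu)^2,\ v\in Y_+,\ |v|\le\eps/\mu\}$, a disc of dimension $2k+j=2m-j$. On it,
\[
\Phi\ge(\tfrac13-o(1))\,\eps A(u)+\tfrac12\sigma|v|^2.
\]
Hence $\Phi>0$ away from the centre and $\Phi\ge(1-o(1))\eps^3D(A,g_3)$ on $\partial\Gamma$. This proves the claim about protection.
\end{proof}

\section{The mean number of critical points}\label{kr}

\subsection{The general formula}

The covariance of $s(x)$ is $d^{-n}B_d(x,x)$, where $B_d$ is the Bergman kernel. By the Tian--Catlin--Zelditch expansion~\cite[Theorem 4.1.1]{MM},
\begin{equation}\label{bergman}
d^{-n}B_d(x,x)\sim\mathrm{Id}+\sum_{l\ge1}B^{(l)}(x)\,d^{-l}\quad\text{in }C^\infty(M,\mathrm{End}\,E).
\end{equation}
So $\E S(z)S(z)^*\to e^{|z|^2}\mathrm{Id}$, locally uniformly in $z$ and uniformly in $x$. The kernel $\E S(z)S(z')^*$ is holomorphic in $(z,\bar z')$ and locally bounded by Cauchy--Schwarz. By Montel's theorem it converges to the Bargmann--Fock kernel $e^{\langle z,z'\rangle}\mathrm{Id}$. Hence the density $p_{x,d}$ of the jet $J=(S_0,\dots,S_4)$ satisfies, uniformly in $x$,
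\begin{equation}\label{density}
p_{x,d}(J)=p_\infty(J)+o(1)e^{-c|J|^2}\le Ce^{-c|J|^2},
\end{equation}
where $p_\infty$ is a nondegenerate, unitarily invariant Gaussian density. Spaces of polynomials carry fixed unitarily invariant Hermitian products and the associated Lebesgue measures.

Let $d\alpha$ be the Lebesgue measure of the affine space $\{\alpha:\xi\alpha=z_n\}$. Put $\tau=|\xi|$ and
\[
d\mathfrak m=\tau^{-2n}\,d\alpha\,d\xi,\qquad\cJ=\det(\alpha\alpha^*)^2\,|\det h|.
\]

\begin{proposition}\label{kac}
Almost surely $s$ is generic. For any measurable $\Theta(x,s)\ge0$,
\[
\E\sum_{x\ \mathrm{critical}}\Theta(x,s)=\eps^{-2n}\int_M\int\E[\Theta\,|\,J]\;\cJ\,p_{x,d}(J)\,d\mathfrak m\,dS_2\,dS_3\,dS_4\,d\vol(x),
\]
where $J=(0,\alpha,S_2,S_3,S_4)$.
\end{proposition}

\begin{proof}
Almost surely $s$ is transverse and $Z$ avoids the finitely many critical points of $\rho$. The critical points of $\rho_{|Z}$ then correspond bijectively to those of the Lagrange function $F(x,\xi)=\rho(x)-\re\xi(s(x))$ on the complement of the zero section in $(E\otimes L^d)^*$. At each point, the affine map $s\mapsto dF$ is onto, by~\eqref{density}. So $F$ is almost surely Morse, by Sard's theorem, and the Kac--Rice formula~\cite[Chapter 6]{AW} applies to $dF$. As $H^0(M,E\otimes L^d)$ has finite dimension, this is the coarea formula on $\{(x,\xi,s):dF=0\}$, and it holds for all measurable weights.

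We compute the intensity at $x$ in the rescaled chart, which gives the factor $\eps^{-2n}$. After rescaling $F$ and $\xi$, we may take $F=\phi-\re\xi S$, whose differential at $z=0$ is $(z_n-\xi\alpha,-S_0)$. The map $\alpha\mapsto\xi\alpha$ has normal Jacobian $\tau^{2n}$. The Hessian of $F$ is a matrix bordered by $\alpha$, and the absolute value of its determinant is $\cJ$. This proves the formula, and shows that $\rho_{|Z}$ is Morse. The formula also shows that almost surely no critical point lies on $\partial U$.
\end{proof}

Let $\beta:\C^{n-1}\to\ker\xi$ be the restriction of $\alpha$. In an orthonormal basis adapted to $\xi$, the first row of $\alpha$ is $z_n/\tau$ and the other rows are free. So
\begin{equation}\label{polar}
\det(\alpha\alpha^*)=\tau^{-2}\det(\beta\beta^*),\qquad|\alpha|\ge1/\tau,\qquad\tau^{-2n}d\xi=\tau^{-2m-1}d\tau\,d\hat\xi,
\end{equation}
where $\hat\xi$ runs over the unit sphere. In particular, the Gaussian factor in~\eqref{density} absorbs all negative powers of $\tau$ near $\tau=0$.

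\subsection{Exceptional events}

\begin{lemma}\label{regular}
The probability that $s$ is not $\eta$-regular is at most $d^C\eta^c$. The probability that $\sup|s|>\log d$ is $O(d^{-a})$ for every $a$.
\end{lemma}

\begin{proof}
The submean inequality on balls of radius $\eps$ gives $\sup|s|^q\le C^qd^n\int_M|s|^q$ for $q\ge1$. Hence $\E\sup|s|^q\le d^n(Cq)^{q/2}$, and $q=\log d$ gives the second assertion. With the Cauchy estimates we also get $\E\|s\|_{C^2}\le d^C$.

Let $B=\eta^{-1/(2n+2)}$, so that $\Pp(\|s\|_{C^2}>B)\le d^C/B$. Suppose that $\|s\|_{C^2}\le B$ and that $s$ is not $\eta$-regular. Then $|s|$ and the smallest singular value of $\nabla s$ are both at most $CB\eta$ on some ball of radius $\eta$. At a fixed point, the second condition forces some row of $S_1$ to be within $CB\eta$ of the span of the others, which has complex codimension at least $m+1$. By~\eqref{density}, the two conditions hold together with probability at most $C(B\eta)^{2r+2(m+1)}=C(B\eta)^{2n+2}$. By Fubini's theorem and Markov's inequality, the ball exists with probability at most $CB^{2n+2}\eta^2=C\eta$.
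\end{proof}

Let $\cN$ be the total number of critical points. All the Betti numbers and defects under study are at most $\cN+C$.

\begin{lemma}\label{rare}
For every event $\mathcal E$, $\E[\cN\mathbf 1_{\mathcal E}]\le d^C\,\Pp(\mathcal E)^c$. For $t\le t_0$, the mean number of critical points with value in $[-t,t]$ is at most $Cd^nt$.
\end{lemma}

\begin{proof}
By~\eqref{polar}, $\cJ\le C\tau^{-4}|\alpha|^{4r-4}(\tau|S_2|+|d\rho(x)|^{-1})^{2m}$. The second assertion follows from Proposition~\ref{kac}. Now take
\[
\Theta=1+\tau+\sup|s|+|d\rho(x)|^{-1}+\cJ^{-1}.
\]
We have $\sup|s|^2\le C\sum|\zeta_i|^2$, so Gaussian regression gives $\E[\sup|s|\,|\,J]\le C(|J|+d^n)$. The function $|d\rho|^{-2m-1}$ is integrable, because $\rho$ is Morse and $2m+1<2n$. Hence $\E\sum\Theta\le d^C$.

At a critical point with $\Theta\le T$, the norms of $\alpha$ and $h$ are at most $(dT)^C$. Since $\cJ\ge1/T$, so are the norms of the inverses of $\alpha_{|K^\perp}$ and $h$. The derivatives of $S$ and $\phi$ of order at most $3$ obey the same bound near $0$. By the implicit and inverse function theorems, no other critical point lies within distance $(dT)^{-C}$. So there are at most $(dT)^C$ such points, and
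$\E[\cN\mathbf 1_{\mathcal E}]\le(dT)^C\Pp(\mathcal E)+d^C/T$. Take $T=\Pp(\mathcal E)^{-1/(C+1)}$.
\end{proof}

\subsection{Critical points of small index}

We rewrite Proposition~\ref{kac} for the points of index $j=m-k$ with $-\eps\le\rho(x)<0$, in the variables of Section~\ref{local}. In the Takagi factorization, the Lebesgue measure $dQ$ is a constant times the product of $\prod\sigma_i\prod_{i<l}(\sigma_l^2-\sigma_i^2)\,d\sigma$ and of the Haar measure of $U(m)$~\cite[\S3.5]{hua}. Applying this in dimensions $m$, $k$ and $j$ gives
\[
dQ=c_{m,k}\,\eps^{k(k+1)}\,V\,dN\,dQ''\,dP,\qquad V=\prod_{i\le k<l}(\sigma_l^2-\sigma_i^2)_+,
\]
with $N\in\grass_\C(k,K)$. Let $S_2^\circ$ be the orthogonal projection of $S_2$ on the kernel of $S_2\mapsto Q$. Put
\[
\y=(\xi,\alpha,N,Q'',S_2^\circ),\qquad d\y=c_{m,k}\,\tau^{-m(m+1)}\,d\mathfrak m\,dN\,dQ''\,dS_2^\circ,
\]
so that $d\mathfrak m\,dS_2=\eps^{k(k+1)}V\,d\y\,dP$. Let $\cY$ be the manifold of all $\y$ with $\alpha$ onto and $Q''$ nondegenerate. Note that $R$ is a positive continuous function on $\cY$.

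For fixed $\y$ and $P$, let $\tilde p_{x,d}\,dg_3\,dg_4$ be the image of the measure $p_{x,d}\,dS_3\,dS_4$ under~\eqref{triangular}. The critical points under consideration then have intensity
\begin{equation}\label{intensity}
\eps^{k(k+3)-2n}\,I_{x,d}\;d\y\,dP\,dg_3\,dg_4\,d\vol(x),\qquad I_{x,d}=\mathbf 1_{\{\Ind h=j\}}\,\eps^{-2k}\cJ\,V\,\tilde p_{x,d}.
\end{equation}
We write $C_\alpha$ for any quantity of the form $C(1+|\alpha|)^C$.

\begin{lemma}\label{dom}
\begin{enumerate}
\item We have $I_{x,d}\le\mathbf 1_{\{|P|\le C_0\}}\,\bar I(\y)\,\gamma(g_3,g_4)$, where $\int C_\alpha R^{-3}\bar I\,d\y<\infty$ and $\gamma$ is a probability density depending only on $\y,P,d$. Under $\gamma$, the density of $g_3$ and the conditional density of $g_4$ given $g_3$ are at most $C_\alpha$.
\item Fix $\kappa>0$ and a compact subset of $\cY$. For $\y$ in this subset and $A\ge\kappa|\cdot|^2$, uniformly,
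\[
\int I_{x,d}\,dg_4=\det A\cdot I_\infty(\y,g_3)+o(1)e^{-c'|g_3|^2},
\]
with $c'>0$ depending on the subset. The function $I_\infty$ depends only on $n,r,k$. It is positive, continuous and $U(n-1)$-invariant, and both $I_\infty$ and $\int I_\infty\,dg_3$ are at most $C_\alpha\bar I$.
\item For $\y$ in the same subset and $d$ large, if $A\ge\kappa|\cdot|^2$ fails, then the bound in 1 holds with an extra factor $C\kappa$. Here $C$ is independent of $\kappa$ and of the subset.
\end{enumerate}
\end{lemma}

\begin{proof}
1. Bound $p_{x,d}$ by a product of Gaussian densities, using~\eqref{density}, and let $\gamma$ be the resulting law of $(g_3,g_4)$. The claims on $\gamma$ follow from~\eqref{triangular} and $1/\tau\le|\alpha|$. By~\eqref{weyl} we may take
\[
\bar I=C\det(\alpha\alpha^*)^2\prod_{l>k}\big((1+\sigma_l)^2\sigma_l^{2k}\big)\,e^{-c(|\alpha|^2+|Q''|^2/\tau^2+|S_2^\circ|^2)}.
\]
Recall that $R^{-3}=\sigma^{-3}\varsigma^{-6}$. We first integrate in $Q''$. The Takagi Jacobian contains $\prod\sigma_l$, and $2k+1\ge3$, so $\sigma^{-3}$ creates no divergence. Substitute $Q''=\tau\tilde Q$ and use $m(m+1)=j(j+1)+2jk+k(k+1)$. Together with $\tau^{-m(m+1)}$, this integral contributes at most $C_\alpha\tau^{2j-k(k+1)}$. Next, $\varsigma^{-2}\le C_\alpha/\det(\alpha\alpha^*)$, so
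\[
\det(\alpha\alpha^*)^2\varsigma^{-6}\le C_\alpha\,\tau^2/\det(\beta\beta^*).
\]
By Gram--Schmidt, $\det(\beta\beta^*)$ is a product of squared distances from the rows of $\beta$ to subspaces of complex codimension at least $m+1\ge2$. Its inverse is therefore integrable against a Gaussian. By~\eqref{polar} we are left with $\int_0^\infty\tau^{1-k(k+3)}e^{-c/\tau^2}d\tau$, which is finite.

2 and 3. On a compact subset of $\cY$, the restriction of $h$ to $N'$ is $\re Q''+O(\eps)$. It is uniformly invertible, of index $j$. Its Schur complement is $\eps\tilde A$ with $\tilde A=A+O(\eps)$. So
\begin{equation}\label{schur}
\Ind h=j+\Ind\tilde A,\qquad\eps^{-2k}|\det h|=(1+O(\eps))\,|\det\tilde A|\,|\det\re Q''|.
\end{equation}
With~\eqref{density}, this gives 2, where
\[
I_\infty=\det(\alpha\alpha^*)^2\,|\det\re Q''|\prod_{l>k}\sigma_l^{2k}\int\tilde p_\infty\,dg_4
\]
is evaluated at $Q=0\oplus Q''$. The bounds on $I_\infty$ follow as in 1. If $\Ind h=j$ and $A\ge\kappa|\cdot|^2$ fails, then the smallest eigenvalue of $\tilde A$ lies in $[0,2\kappa]$. Hence $|\det\tilde A|\le C\kappa$, which gives 3.
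\end{proof}

We can now define $\Psi_k$. The measure $d\y$ is $U(n-1)$-invariant, so it disintegrates equivariantly as $d\y_N\,dN$ over $N\in\grass_\C(k,\C^{n-1})$. Put $W(g)=\int I_\infty(\y,g)\,d\y_N$. By invariance, $W$ is a unitarily invariant function of a cubic form on $N\cong\C^k$, the same for all $N$. By Lemma~\ref{dom} it is positive, bounded and integrable. For a Hermitian form $\cL$ on $\C^k$, put
\begin{equation}\label{Psi}
\Psi_k(\cL)=\pi^{\nu_k}\int_{\{P\,:\,A=\cL+\re P>0\}}\det A\cdot\bar D(A)\,dP,
\end{equation}
where
\[
\bar D(A)=\int D(A,g)W(g)\,dg\quad(k\ge2),\qquad\bar D(A)=\frac{W(0)}4\int_0^{2\pi}D(A,e^{i\vartheta}u^3)\,d\vartheta\quad(k=1).
\]
For $k=1$, we normalize $dg$ as the area measure of the coefficient of $u^3$.

We have $D(A,g)\le C|A|^3|g|^{-2}$, and $|g|^{-2}$ is locally integrable for $k\ge2$. Also, $A>0$ implies $|P(u)|<\cL(u)$ for $u\ne0$. So $\Psi_k$ is finite, continuous by dominated convergence, and nonzero exactly when $\cL>0$. It is homogeneous of degree $k(k+3)+3$.

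\section{Applications}\label{app}

\subsection{The mean defect}

\begin{theorem}\label{defect}
For $1\le k\le m$, $\E e_k(U)=(C_k(U)+o(1))\lambda_k(d)$.
\end{theorem}

\begin{proof}
Take $\eta=d^{-a}$, so that $\delta=O(\eps^2\log d)$. By Lemmas~\ref{regular} and~\ref{rare}, for $a$ large, the sections which are not $\eta$-regular or have $\sup|s|>\log d$ contribute $o(d^{\nu_k})$ to every mean below. For the other sections we use Lemmas~\ref{count} and~\ref{life}.

We divide all means by $\eps^{k(k+3)+4-2n}=(\pi d)^{\nu_k}$. Near the boundary, $d\vol(x)=(1+O(\delta))\,d\vol(x_0)\,d\rho$. The quantities $A,R,\ell$, as well as the bounds and the limit in Lemma~\ref{dom}, are functions of $(x_0,\y,P,g_3,g_4)$ and do not involve $\rho(x)$. So a condition $|\rho(x)|\le\eps^4T$, with $T$ a function of these variables, produces the factor $T$ when we integrate~\eqref{intensity} in $\rho$.

\emph{Points of lower index.} If $k=m$, then $\cN^{\rm low}=0$. Otherwise, Lemma~\ref{dom} with $k+1$ in place of $k$ shows that the normalized mean of $\cN^{\rm low}$ is $O(\eps^{2k+4}\delta\eps^{-4})=o(1)$.

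\emph{Points which are not tame.} Let $b=\binom{k+2}3$ be the dimension of the space of cubic forms on $N$. By Lemma~\ref{dom},
\begin{equation}\label{tail}
\gamma(\ell>t)\le C_\alpha\min(1,\eps/t)^{2b}\min(1,\eps/t^2)^2\le C_\alpha\,\eps^{5/2}t^{-3}.
\end{equation}
For $t=\eps^{1/10}R$ this is $C_\alpha\eps^{11/5}R^{-3}$. Also $\mathbf 1_{\{\eps>\eps^{1/10}R\}}\le\eps^{27/10}R^{-3}$. So the points with $|\rho(x)|\le\delta$ which are not tame contribute $O(\eps^{11/5}\delta\eps^{-4})=o(1)$.

Now choose compact sets $\cY_\kappa\subset\{R\ge\kappa\}$ increasing to $\cY$ as $\kappa\downarrow0$. Call $x$ \emph{good} if $\y\in\cY_\kappa$, $A\ge\kappa|\cdot|^2$ and $|g_3|\ge\eps^{1/2-\kappa}$. Put $L_k=\lambda_k(d)/d^{\nu_k}$.

\emph{Tame surviving points which are not good.} By Lemma~\ref{life}, we may take $T=C(\ell/\eps)^2$. Integrating the first bound of~\eqref{tail} against $2t\,dt$ gives $\int T\,d\gamma\le C_\alpha L_k$. The logarithm appears for $b=1$, from the range $\eps\le t\le\eps^{1/2}$. By parts 1 and 3 of Lemma~\ref{dom}, the points which violate one of the first two conditions contribute at most
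\[
CL_k\Big(\kappa+\int_{\cY\setminus\cY_\kappa}C_\alpha\bar I\,d\y\Big).
\]
On the event $|g_3|<\eps^{1/2-\kappa}$, the factor $\min(1,\eps/t)$ in~\eqref{tail} improves to $\min(\eps^{1/2-\kappa},\eps/t)$. For $k\ge2$ the corresponding contribution is $O(\eps^{(1-2\kappa)(b-1)})=o(1)$. For $k=1$ it is at most
\[
C\eps^{-2}\Big(\int_0^{\eps^{1/2+\kappa}}\eps^{1-2\kappa}t\,dt+\int_{\eps^{1/2+\kappa}}^{\eps^{1/2}}\frac{\eps^2}t\,dt+\int_{\eps^{1/2}}^\infty\frac{\eps^4}{t^5}\,dt\Big)\le C(1+\kappa\log d).
\]
After division by $L_k$, all these terms tend to $0$ when $d\to\infty$ and then $\kappa\to0$.

\emph{Good points.} For these, $\eps^4D(A,g_3)=O(\eps^3)=o(\delta)$. By Lemmas~\ref{life} and~\ref{dom}, the normalized mean number of good surviving points is at most, and that of good protected points is at least,
\[
\int_{\partial U}\int_{\cY_\kappa}\int_{A\ge\kappa|\cdot|^2}\det A\int_{|g|\ge\eps^{1/2-\kappa}}D(A,g)\,I_\infty(\y,g)\,dg\,dP\,d\y\,d\vol(x_0)+o(L_k).
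\]
For $k\ge2$, the inner integral tends to the integral over all $g$. For $k=1$, the function $D$ is homogeneous of degree $-2$ in $g$. In polar coordinates, the inner integral is therefore
\[
\Big(\frac14-\frac\kappa2\Big)\log d\cdot I_\infty(\y,0)\int_0^{2\pi}D(A,e^{i\vartheta}u^3)\,d\vartheta+o(\log d).
\]
Let $d\to\infty$ and then $\kappa\to0$. Lemma~\ref{count}, monotone convergence, \eqref{Ck} and~\eqref{Psi} give the result.
\end{proof}

\begin{proposition}\label{fail}
If $1\le k\le\min(m,p(U))$ and $\nu_k\ge0$, then $\liminf_{d\to\infty}\Pp(e_k(U)>0)>0$.
\end{proposition}

\begin{proof}
Fix a small $\kappa$, on which constants may now depend. Let $X$ count the critical points $x$ of index $j$ such that
\begin{gather*}
\y\in\cY_\kappa,\qquad A\ge\kappa|\cdot|^2,\qquad|g_3|\le1/\kappa,\qquad|dg_3(u)|\ge\kappa|u|^2\ \text{ for all }u\in N,\\
-c_2\eps^4<\rho(x)<0,\qquad\sup_{|z|\le1}|S|\le B.
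\end{gather*}
For $c_2$ small, Lemmas~\ref{count}, \ref{life} and~\ref{regular} give $e_k(U)\ge X-\cN^{\rm low}$ with probability tending to $1$. Without the last condition, the mean count lies between $cd^{\nu_k}$ and $Cd^{\nu_k}$, by Lemma~\ref{dom} and since $k\le p(U)$. Gaussian regression and the submean inequality give $\E[\sup_{|z|\le1}|S|\,|\,J]\le C(1+|J|)$. So the last condition removes at most $Cd^{\nu_k}/B$ from the mean. We fix $B$ such that $\E X\ge cd^{\nu_k}$.

\emph{Close pairs.} Let $x$ be counted by $X$, and work in its rescaled chart. On a ball of fixed radius, $\{S=0\}$ is the graph of $w$, and $f$ has bounded derivatives. A critical point above $z=u+v\in N\oplus N'$ satisfies $|df(z)|\le C\eps|z|$. Since $\partial_vf=dQ''(v)+O(|z|^2)$, we get $|v|\le C(\eps|z|+|z|^2)$. Then $\partial_uf=dg_3(u)+O(\eps|z|+|z|^3)$, so $\kappa|u|^2\le C(\eps|z|+|z|^3)$. Hence $|z|\le c$ implies $|z|\le C\eps$. On the other hand, at a counted point the Hessian has an inverse of norm $O(1/\eps)$, by the block decomposition behind~\eqref{schur}. So counted points are $c\eps$-separated in the chart. It follows that, for some $c_3>0$, at most $C$ counted points lie within distance $c_3\eps$ of $x$ in $M$.

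\emph{Distant pairs.} If $\mathrm{dist}(x,x')\ge c_3\eps$, the pair of jets $(J,J')$ at $x$ and $x'$ is uniformly nondegenerate. To see this, take a sequence along which $\mathrm{dist}(x,x')/\eps$ converges in $[c_3,\infty]$. If the limit is finite, use the convergence to the Bargmann--Fock field, whose jets at two distinct points are jointly nondegenerate by polynomial interpolation. If it is infinite, the cross-covariance tends to $0$, by the Cauchy estimates and the bound $|B_d(x,x')|\le Cd^ne^{-c\sqrt d\,\mathrm{dist}(x,x')}$ of~\cite[Theorem 1]{MM2}. So the joint density is at most $Ce^{-c(|J|^2+|J'|^2)}$. The proof of Proposition~\ref{kac} applies to such pairs, with this joint density and the product of the two factors $\cJ$. Bounding each factor as in Lemma~\ref{dom}, we find at most $Cd^{2\nu_k}$ counted pairs on average.

Since $\nu_k\ge0$, we obtain $\E X^2\le C(\E X)^2$. The Paley--Zygmund inequality gives $\Pp(X>\E X/2)\ge c$. Finally $\E\cN^{\rm low}=o(d^{\nu_k})$, so $\Pp(\cN^{\rm low}\ge\E X/2)\to0$.
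\end{proof}

\subsection{The Euler characteristic}

\begin{proposition}\label{euler}
There is an asymptotic expansion $(-1)^m\E\chi(Z\cap U)\sim\sum_{l\ge0}\chi_ld^{n-l}$ in integer powers of $d$, with $\chi_0=\binom{n-1}{r-1}\int_U\omega^n$.
\end{proposition}

\begin{proof}
By Morse theory, $\chi(Z\cap U)$ is the sum of the signs of $\det h$ over the critical points in $U$. Let $\Sigma_{x,d}$ be the covariance of $(S_0,S_1,S_2)$, let $\Sigma_\infty$ be its limit, and write $p_\Sigma$ for the Gaussian density of covariance $\Sigma$. By Proposition~\ref{kac}, $\E\chi(Z\cap U)=\eps^{-2n}\int_U\mathcal F(\Sigma_{x,d},\eps\Lambda_x)\,d\vol(x)$, where
\[
\mathcal F(\Sigma,\Lambda)=\int\det(\alpha\alpha^*)^2\det\big((\Lambda-\re\xi S_2)_{|K}\big)\,p_\Sigma(0,\alpha,S_2)\,d\mathfrak m\,dS_2.
\]
By~\eqref{polar}, this is a polynomial of degree at most $2m$ in $\Lambda$, whose coefficients are smooth in $\Sigma$ near $\Sigma_\infty$. Let $\iota(S_0,S_1,S_2)=(-S_0,S_1,-S_2)$. Since $K$ has even real dimension, the substitution $S_2\mapsto-S_2$ gives $\mathcal F(\iota\Sigma\iota,-\Lambda)=\mathcal F(\Sigma,\Lambda)$.

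Up to factorials, the entry of $\Sigma_{x,d}$ with multi-indices $(a,b)$ is $\eps^{|a|+|b|}$ times the derivative $\partial^a\bar\partial^b$ at $0$ of the covariance of $s(z)$ in the chosen frame. This covariance is $h_L(z)^{-d}$ times a matrix which, by~\eqref{bergman}, has a $C^\infty$ expansion in powers of $1/d$. As $\log h_L=O(|z|^2)$, each factor $d$ uses at least two derivatives. So the entry has a uniform expansion in nonnegative powers of $\eps$, all of the parity of $|a|+|b|$. Thus any truncation $\Sigma_x(\eps)$ of the expansion satisfies $\Sigma_x(-\eps)=\iota\Sigma_x(\eps)\iota$.

It follows that $\eps\mapsto\mathcal F(\Sigma_x(\eps),\eps\Lambda_x)$ is smooth and even. Each of its derivatives near $0$, like $\partial_\Sigma\mathcal F$, is $O(|d\rho(x)|^{-2m})$, which is integrable. Taylor's formula gives the expansion.

The leading coefficient is $\vol(U)$ times a constant independent of $U$, so it can be computed for $U=M$. There, with $E_d=E\otimes L^d$, the adjunction formula gives
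\[
\chi(Z)=\int_Mc(TM)\,c(E_d)^{-1}c_r(E_d)\sim(-1)^m\binom{n-1}{r-1}d^n\int_M\omega^n.\qedhere
\]
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $\eta=e^{-cd}$ with $c$ small. By Lemmas~\ref{regular} and~\ref{rare}, outside an event of exponentially small probability, $s$ is generic and $\eta$-regular and $\rho_{|Z}$ has no critical value in $[-\eta,\eta]$. By Lemma~\ref{rare}, the exceptional event contributes an exponentially small amount to all the means. After decreasing $c$, Proposition~\ref{identities} gives
\begin{align*}
\E b_{m-k}(Z\cap U)&=b_{m-k}(U)+\E e_k(U)+O(e^{-cd}),\\
\E b_{m+k}(Z\cap U)&=b_{m+k+2r}(U)+\E e_{k+1}(U')+O(e^{-cd}).
\end{align*}
By Propositions~\ref{identities} and~\ref{flat}, $\E e_k(U)=O(e^{-cd})$ for $k>\min(m,p(U))$, and likewise for $U'$. Theorem~\ref{defect}, applied to $U$ and $U'$, covers the other cases. This proves the first two formulas.

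Next, $b_m=(-1)^m\chi-\sum_{k\ge1}(-1)^k(b_{m-k}+b_{m+k})$ for $Z\cap U$. Since $\lambda_k=o(\lambda_1)$ for $k\ge2$, there is an integer $\beta_U$, independent of $d$, such that
\[
\E b_m(Z\cap U)=(-1)^m\E\chi(Z\cap U)+\beta_U+(C_1(U)+o(1))\,d^{n-4}\log d.
\]
Apply Proposition~\ref{euler}. If $n\le3$, the constant $\beta_U$ is added to the coefficient $a_n$. If $n\ge4$, it is $o(d^{n-4}\log d)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{lefschetz}]
By Proposition~\ref{identities} and Lemma~\ref{regular}, with probability $1-O(e^{-cd})$ the map is onto in all degrees $i\le m$, and its kernel in degree $m-k$ has dimension $e_k(U)$. If $k>p(U)$, or if $\binom{k+2}2\ge n$, that is $\nu_k\le-1$, we have shown that $\E e_k(U)\to0$. Then $e_k(U)=0$ with probability tending to $1$. In the remaining case, Proposition~\ref{fail} applies.
\end{proof}

\end{document}
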